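\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\defn}[1]{\emph{\textbf{#1}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\bal}{bal}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\fin}{end}
\DeclareMathOperator{\New}{New}
\renewcommand{\paragraph}[1]{\vspace{.3cm}\noindent\textbf{\boldmath #1} }

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\title{Online List Labeling: Reaching the $\log n$ Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online list labeling, a changing set of $n$ elements must be kept sorted in an array of $m$ slots, and an insertion or deletion costs the number of elements that it moves. For $m=(1+\Theta(1))n$, randomization has lowered the classical $O(\log^2 n)$ cost to $O(\log^{3/2} n)$ in expectation, and then to $O(\log n\,(\log\log n)^3)$ in amortized expectation. The known lower bound is $\Omega(\log n)$.

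We close this gap with a randomized algorithm whose expected cost is $O(\log n)$ for every operation, without amortization. For $m=(1+\epsilon)n$ and any $\epsilon\in[1/n,1]$, its expected cost is $O(\epsilon^{-1}\log(\epsilon n+2))$.

We also prove that every randomized algorithm has amortized expected cost $\Omega(\epsilon^{-1}\log(\epsilon n+2))$, so the algorithm is optimal at every density. Our bounds further show that the optimal expected cost of filling an array of $m$ slots is $\Theta(m\log^2 m)$.
\end{abstract}

\section{Introduction}

The \defn{list-labeling problem}, introduced by Itai, Konheim, and Rodeh~\cite{IKR}, asks how cheaply one can keep an array sorted. The array has $m$ slots and holds $n$ elements. Elements are inserted and deleted online, and the \defn{cost} of an operation is the number of elements that it moves.

When $m=n^{1+\Theta(1)}$, the optimal cost is $\Theta(\log n)$, with or without randomization~\cite{BKS13,Saks}. The harder case is the \defn{linear regime} $m=(1+\Theta(1))n$. Here Itai et al.\ obtained amortized cost $O(\log^2 n)$, which is optimal for deterministic algorithms~\cite{BKS12}. In 2022, Bender, Conway, Farach-Colton, Koml\'os, Kuszmaul, and Wein~\cite{Zeno} showed that randomization helps. Their main theorem gives expected cost $O(\epsilon^{-1}\log^{3/2}n)$ per operation when $m\ge(1+\epsilon)n$. In 2024, the See-Saw algorithm of Bender, Conway, Farach-Colton, Koml\'os, Kouck\'y, Kuszmaul, and Saks~\cite{SeeSaw} achieved amortized expected cost $O(\log n\,(\log\log n)^3)$ in the linear regime. A preprint of Seybold~\cite{Seybold} also states an amortized bound of the form $O(\log n\operatorname{polyloglog} n)$.

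The best lower bound for randomized algorithms is $\Omega(\log n)$, due to Bul\'anek, Kouck\'y, and Saks~\cite{BKS13}. It has remained open whether this bound can be attained in linear space.

\paragraph{Reaching the $\log n$ bound.}
We give a randomized algorithm with expected cost $O(\log n)$ in the linear regime (Corollary~\ref{cor:eps}). The bound holds for each individual operation. To our knowledge, the best previous bound of this unamortized kind was the $O(\log^{3/2}n)$ of~\cite{Zeno}. Together with~\cite{BKS13}, our result shows that the randomized complexity of list labeling is $\Theta(\log n)$ whenever $(1+\Omega(1))n\le m\le n^{O(1)}$.

The algorithm also covers dense arrays (Theorem~\ref{thm:upper}). If $m\ge(1+\epsilon)n$ with $0<\epsilon\le1$, then each operation has expected cost
\[
O\big(\epsilon^{-1}\log(\epsilon n+2)\big).
\]

\paragraph{The main tool: a game that may be lost occasionally.}
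A list-labeling algorithm must find room for every element. We reduce this task to a more forgiving one, the \defn{supply game}, in which certain locations are marked and each marked location must receive extra space only with probability $0.99$. Wherever the game is won, the recursive subproblem becomes sparser and hence cheaper. These savings pay both for the game and for the locations at which it is lost.

\paragraph{A matching lower bound at every density.}
For all $\epsilon\in[1/n,1]$, we show that every randomized algorithm on $\lceil(1+\epsilon)n\rceil$ slots has amortized expected cost $\Omega(\epsilon^{-1}\log(\epsilon n+2))$ (Theorem~\ref{thm:lower}). We know of no earlier lower bound for unrestricted randomized algorithms in which the factors $\epsilon^{-1}$ and $\log n$ multiply. The same argument shows that our $O(m\log^2m)$ cost for filling an array is optimal (Corollary~\ref{cor:fill}). For deterministic algorithms that cost is $\Theta(m\log^3m)$~\cite{BKS12}.

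\paragraph{Paper outline.}
Section~\ref{sec:prelims} fixes the model and proves two inequalities, and Section~\ref{sec:overview} explains the ideas informally. Section~\ref{sec:game} solves the supply game. Section~\ref{sec:upper} turns that solution into a list-labeling algorithm. Section~\ref{sec:lower} proves the lower bound, and Section~\ref{sec:related} discusses related work and the origins of our techniques.

\section{Preliminaries}\label{sec:prelims}

\paragraph{The list-labeling problem.}
We use the model of~\cite{Zeno}. The array size $m$ is fixed, and the array starts empty. Each operation inserts or deletes an element at a specified rank. After each operation, the elements must occupy distinct slots in sorted order. The cost is the number of elements moved, counting the one inserted or deleted. The adversary is \defn{oblivious}: the operation sequence does not depend on the algorithm's random bits. Logarithms are base two, and all hidden constants are absolute.

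\paragraph{Trees and maximal functions.}
We work in a complete binary tree with $b=2^L$ leaves, and identify each \defn{node} with the set of leaves below it. Any two nodes are then nested or disjoint. For a function $g$ on the leaves, write $g(v)=\sum_{z\in v}g(z)$ and $\overline g(v)=g(v)/|v|$. The \defn{maximal function} of a set $A$ of leaves is
\[
M_A(z)=\max_{\text{nodes }v\ni z}\frac{|A\cap v|}{|v|}.
\]

\begin{lemma}\label{lem:overlap}
For sets of leaves $A,B$ and $\lambda>0$,
\[
\big|\{M_A\ge\lambda\}\cap\{M_B\ge\lambda\}\big|\le\lambda^{-3/2}\sum_{x\in B}\sqrt{M_A(x)}.
\]
\end{lemma}
\begin{proof}
The set $\{M_B\ge\lambda\}$ is the disjoint union of the maximal nodes $v$ with $|B\cap v|\ge\lambda|v|$. Fix such a $v$. We claim that every $x\in v$ satisfies
\[
|\{M_A\ge\lambda\}\cap v|\le|v|\sqrt{M_A(x)/\lambda}.
\]
This is trivial if $M_A(x)\ge\lambda$. Otherwise $A$ has density below $\lambda$ in every node containing $v$, so $\{M_A\ge\lambda\}\cap v$ is a disjoint union of subnodes of $v$ in which $A$ has density at least $\lambda$. Its size is at most $|A\cap v|/\lambda\le|v|M_A(x)/\lambda$, which gives the claim. Now average the claim over $x\in B\cap v$, use $|v|\le|B\cap v|/\lambda$, and sum over $v$.
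\end{proof}

\paragraph{A maximal inequality.}
Doob's inequality says that a martingale $X_0,\dots,X_r$ satisfies $\E\max_lX_l^2\le4\E X_r^2$. We need the following consequence.

\begin{lemma}\label{lem:doob}
Let $\zeta_1,\dots,\zeta_r$ be independent random variables of mean zero, and let $y_1,\dots,y_r:\{0,\dots,d\}\to[0,\infty)$ be fixed nondecreasing functions. Then
\[
\E\max_{e\le d}\Big(\sum_l\zeta_ly_l(e)\Big)^2\le4\sum_l\Var(\zeta_l)\,y_l(d)^2.
\]
\end{lemma}
\begin{proof}
Discard the terms with $y_l(d)=0$. Take random $\tau_l$, independent of each other and of the $\zeta_l$, with $\Pr[\tau_l\le e]=y_l(e)/y_l(d)$. Then $\sum_l\zeta_ly_l(e)=\E_\tau\sum_{l:\tau_l\le e}\zeta_ly_l(d)$. For fixed $\tau$, the inner sums form a martingale in $e$. Apply Jensen's inequality and then Doob's.
\end{proof}

\section{Technical Overview}\label{sec:overview}

This section gives intuition only. Suppose that $m=2n$.

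Consider a recursive scheme that rebuilds a subproblem only after it has grown by a constant fraction. This costs $O(1)$ per level. However, a busy subproblem can lose a constant factor of its free space at every level, and these losses compound. We arrange instead for busy subproblems to \emph{gain} a constant factor, most of the time.

Let $\rho$ be a subproblem's ratio of elements to free slots, and let $D$ be its logarithmic size. We aim for cost proportional to $D(9+\rho)$. We handle about $L=\rho D$ levels in one block, at cost $O(L)$ per insertion. If an insertion lands in a busy part of the block, the supply game halves $\rho$ in expectation, which saves $\Omega(\rho D)$. Otherwise the insertion descends all $L$ levels, and the decrease in $D$ pays for the block.

To win the supply game, we must bring space to each marked leaf $x$. This deprives the neighbors of $x$, which may be marked next. We therefore overcompensate them from a larger neighborhood, overcompensate that neighborhood from a still larger one, and so on. The chain stops at neighborhoods in which a batch of marks has density about $1/L$. Only these last neighborhoods lose space, and the total loss from $O(L)$ batches is a small constant.

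Drawing on a neighborhood of density $\phi$ costs $1/\phi$ per mark, which is too much. So we do it with probability roughly $\phi$ and scale up the amount drawn. The overcompensation is chosen to dominate the resulting variance.

Batches are merged as in a binary counter. Rebuilding every chain at every merge would still cost a factor that grows with $L$, so a merge mostly repairs just the places where two batches collide. A mark that causes many collisions lies in many overcompensated neighborhoods. It is then already supplied, and we can ignore it for the time being. This caps the total work per mark at $O(L)$. Finally, we run the merges in the background and execute each at a random moment, which removes the amortization.

\section{The Supply Game}\label{sec:game}

Fix a tree with $b=2^L$ leaves, and let $\delta=2^{-20}$. An \defn{allocation} is a function $S$ from the leaves to $[1/2,\infty)$ whose values sum to $b$. A \defn{redistribution in $v$} replaces $S$ by an allocation that agrees with it outside the node $v$, and costs $|v|$.

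The game starts with $S\equiv1$. In step $t=1,2,\dots$, a previously unmarked leaf $x_t$ is \defn{marked}, and the player responds with a sequence of redistributions. There are at most $\delta b$ steps. This section proves the following.

\begin{proposition}\label{prop:game}
For $L\ge64$, there is a randomized online player such that, for every fixed sequence of marks and every step $t$:
\begin{enumerate}[noitemsep,label=(\alph*)]
\item the expected cost of step $t$ is $O(L)$;
\item for each $z\in\{x_1,\dots,x_t\}$, after step $t$ we have $\Pr[S(z)\ge100]\ge0.99$.
\end{enumerate}
\end{proposition}

Set $\alpha=20000$ and $K=2^{14}\cdot10^6\alpha^2$. Let $k$ be the least integer with $1024^k\ge48\alpha L$, and define
\[
\phi_i=1024^{\,i-k}\quad(0\le i\le k),\qquad\omega=\sqrt{\phi_0}=32^{-k}.
\]
Thus $48\alpha L\le\omega^{-2}=O(L)$. Since $L\ge64$, we have $10k\le L$, so $\phi_0b$ is an integer power of two. For $0\le i<k$, let
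\[
w_i=\alpha(1+2^{-i}),\qquad p_i=\min\{1,K2^i\phi_i\}.
\]

\subsection{Transfers}

The player describes its allocation by a list of transfers. A \defn{transfer} has a \defn{source} node $u$, a \defn{target} node $u'\subseteq u$, and an amount $y>0$. Carrying it out subtracts $y/|u|$ from each leaf of $u$ and adds $y/|u'|$ to each leaf of $u'$.

Carrying out every transfer might overdraw some leaves, so we use the following rule. Define the \defn{balance} of a node $v$ by
\[
\bal(v)=1+\sum_{\text{transfers }(u,u',y)}y\left(\frac{\one[u'\supseteq v]}{|u'|}-\frac{\one[u\supseteq v]}{|u|}\right).
\]
Call $v$ \defn{solvent} if every node containing $v$, including $v$ itself, has balance at least $1/2$. The function $S$ is obtained from the constant $1$ by carrying out the transfers with solvent sources.

An \defn{edit at $v$} may add or remove any transfers whose sources lie inside $v$. It may also replace any targets inside $v$ by other targets inside $v$. Here and below, ``inside'' allows equality.

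\begin{lemma}\label{lem:transfers}
For every list of transfers, $S$ is an allocation, and $S(z)=\bal(z)$ at every solvent leaf $z$. An edit at $v$ changes $S$ by a redistribution in $v$.
\end{lemma}
\begin{proof}
Transfers preserve the sum of $S$. If the root is not solvent, then $S\equiv1$. Otherwise, let $u$ be the smallest solvent node containing a given leaf $z$. The transfers that are carried out and subtract from $z$ are exactly those whose sources contain $u$. Every transfer whose target contains $u$ is carried out. Hence $S(z)\ge\bal(u)\ge1/2$, and $S(z)=\bal(z)$ if $u=\{z\}$.

An edit at $v$ does not change the balance of any node that is not inside $v$. It therefore does not change the solvency of such a node. So $S$ is unchanged outside $v$.
\end{proof}

Accordingly, we charge $|v|$ for an edit at $v$.

\subsection{Plans}

Let $A$ be a set of at most $\phi_0b$ leaves. Suppose that each $x\in A$ is given a chain of nodes
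\[
v_0(x)\supseteq v_1(x)\supseteq\dots\supseteq v_k(x)=\{x\},
\]
and define
\[
\Lambda_i(z)=\sum_{x\in A}\frac{\one[z\in v_i(x)]}{|v_i(x)|}.
\]
The chains form a \defn{plan} for $A$ if, for each $i$, every nonzero value of $\Lambda_i$ is at least $\phi_i/2$. The maximal nodes among the $v_i(x)$ are the \defn{$i$-regions}. They partition the support of $\Lambda_i$. For an integer $a\ge0$, the plan has \defn{age} $a$ if
\[
\Lambda_i\le\theta_i(a):=\phi_i\left(1+\frac{a\bmod4^i}{4^i}\right)\qquad\text{for all }i<k.
\]
A plan may have several ages. If it has any, then $\Lambda_i\le2\phi_i$ for all $i\le k$, since $\Lambda_k$ is the indicator of $A$.

\begin{lemma}\label{lem:plans}
Every plan for $A$ has the following properties.
\begin{enumerate}[noitemsep,label=(\alph*)]
\item If a node $u$ is not strictly inside an $i$-region, then $\Lambda_i(u)=|A\cap u|$.
\item The $i$-regions have total size at most $2|A|/\phi_i$.
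\item If $\lambda\le\phi_i/2$ and $\overline\Lambda_i(u)\ge\lambda$, then $M_A\ge\lambda$ throughout $u$.
\item If the plan has an age, then $\omega\sqrt{M_A(z)}\le2\phi_0+100\sum_{i<k}2^{-i}\Lambda_i(z)$ for every leaf $z$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), each $v_i(x)$ is inside $u$ if $x\in u$, and is disjoint from $u$ otherwise. Part (b) holds because the values of $\Lambda_i$ sum to $|A|$. Part (c) follows from (a) unless $u$ is strictly inside an $i$-region. In that case, (a) shows that $A$ has density at least $\phi_i/2$ in that region.

Part (d) is immediate if $M_A(z)\le2\phi_0$. Otherwise choose $i<k$ with $2\phi_i<M_A(z)\le2\phi_{i+1}$. Some node containing $z$ has $A$-density above $2\phi_i$. Since $\Lambda_i\le2\phi_i$, part (a) forces this node to be strictly inside an $i$-region. Thus $\Lambda_i(z)\ge\phi_i/2$, and
\[
\omega\sqrt{M_A(z)}\le\sqrt2\cdot32^{i+1}\phi_0\le50\cdot512^i\phi_0\le100\cdot2^{-i}\Lambda_i(z).\qedhere
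\]
\end{proof}

\paragraph{Spreading a plan.}
The operation $\textsc{Lift}(v,i)$ replaces $v_h(x)$ by $v$ for all $h\le i$ and all $x$ with $v_h(x)\subseteq v$. This keeps the chains nested. Its effect on each $\Lambda_h$ with $h\le i$ is to replace the values on $v$ by their average.

For $i<k$ and $\theta\ge\phi_i$, the operation $\textsc{Spread}(i,\theta)$ works as follows. Call a node $u$ \defn{overfull} if $\overline\Lambda_i(u)>\theta$. The root is not overfull, since $|A|\le\phi_0b$. Apply $\textsc{Lift}(v,i)$ to each maximal node $v$ among the parents of overfull nodes.

\begin{lemma}\label{lem:spread}
$\textsc{Spread}(i,\theta)$ turns a plan into a plan with $\Lambda_i\le\theta$, and does not change $\Lambda_h$ for $h>i$.
\end{lemma}
\begin{proof}
The lifted nodes are disjoint and cover all overfull leaves. A lifted node $v$ has an overfull child, and by maximality is not itself overfull. So $\theta/2<\overline\Lambda_i(v)\le\theta$, and afterwards $\Lambda_i\le\theta$.

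It remains to check that $\overline\Lambda_h(v)\ge\phi_h/2$ for $h\le i$. This is clear if $v$ is strictly inside an $h$-region. Otherwise $v$ is not strictly inside an $i$-region either, and Lemma~\ref{lem:plans}(a) gives $\overline\Lambda_h(v)=\overline\Lambda_i(v)>\phi_i/2$.
\end{proof}

For $r<k$, the operation $\textsc{Reset}(r)$ sets $v_i(x)=v_{r+1}(x)$ for all $x$ and all $i\le r$, which again gives a plan. It then runs $\textsc{Spread}(i,\phi_i)$ for $i=r,r-1,\dots,0$. Afterwards $\Lambda_i\le\phi_i$ for all $i\le r$. In particular, $\textsc{Reset}(k-1)$ builds from $A$ alone a plan that has every age. We call it the \defn{fresh plan} for $A$.

\paragraph{The transfers of a plan.}
For $i<k$, each $i$-region holds an independent \defn{coin}, which is $1$ with probability $p_i$ and $0$ otherwise. If the $i$-region containing $x\in A$ has coin $1$, then the plan contributes an \defn{$i$-transfer} of amount $w_i/p_i$ with source $v_i(x)$ and target $v_{i+1}(x)$.

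We can add or remove all the $i$-transfers of a plan by making one edit at each $i$-region whose coin is $1$. By Lemma~\ref{lem:plans}(b), the expected cost of doing so is at most
\begin{equation}\label{eq:scale}
p_i\cdot2|A|/\phi_i=O(2^i|A|).
\end{equation}
Installing a fresh plan therefore has expected cost $O(2^k|A|)=O(|A|/\omega)$.

\subsection{Merging Two Plans}

For a positive integer $a$, let $r(a)$ be the largest $i<k$ such that $4^i$ divides $a$.

\begin{lemma}\label{lem:merge}
Let $A,B$ be disjoint sets with $|A|+|B|\le\phi_0b$. Plans of age $a$ for $A$ and $B$ can be replaced by a plan of age $a+1$ for $A\cup B$, using edits of expected total cost
\[
O\Big(2^{r(a+1)}(|A|+|B|)+\omega^{-1}\sum_{x\in B}\sqrt{M_A(x)}\Big).
\]
The new chains do not depend on the coins. Each new region receives either an old coin or a newly flipped one, by a rule that ignores coin values and uses no coin twice.
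\end{lemma}
\begin{proof}
Write $r=r(a+1)$. The merge has three phases.
\begin{enumerate}[noitemsep]
\item Take the union of the two families of chains, which is a plan. Each of its regions was a region of an old plan and keeps its coin. In a tie, keep the coin from $A$.
\item For $i=k-1,\dots,r+1$, run $\textsc{Spread}(i,\theta_i(a+1))$. A region created by a lift gets a new coin, and surviving regions keep theirs.
\item Run $\textsc{Reset}(r)$, and give new coins to all $i$-regions with $i\le r$.
\end{enumerate}
By Lemma~\ref{lem:spread}, the result has age $a+1$. In Phase 3 we simply replace all $i$-transfers with $i\le r$. By~\eqref{eq:scale}, this has expected cost $O(2^r(|A|+|B|))$.

For the other phases, let $\lambda_i=\phi_i/(2\cdot4^i)$ and $X_i=\{M_A\ge\lambda_i\}\cap\{M_B\ge\lambda_i\}$.

In Phase 1, an old $i$-region loses its coin only if it lies inside an $i$-region of the other plan. The regions that lose their coins are disjoint, and they lie in $X_i$ by Lemma~\ref{lem:plans}(c). Each needs one edit, and only if its old or its new coin is $1$. The expected cost is at most $\sum_i2p_i|X_i|$.

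In Phase 2, consider the effect of $\textsc{Lift}(v,i)$ on the $h$-transfers. There is no effect unless $h\le i$. If $v$ is inside an $h$-region, then one edit at $v$ suffices, and it is needed only if that region's coin is $1$. Otherwise, we remove the transfers of the $h$-regions inside $v$ and add those of the new region $v$. In both cases the expected cost is at most $2p_h|v|$. Summing over $h\le i$, the lift has expected cost $O(2^i\phi_i|v|)$.

We next show that every node $u$ that is overfull in $\textsc{Spread}(i,\theta_i(a+1))$ lies in $X_i$. Let $\Lambda_i^A$ and $\Lambda_i^B$ belong to the old plans. The current $\Lambda_i$ arises from their sum by repeatedly averaging over nodes. Hence its average on $u$ equals the average of $\Lambda_i^A+\Lambda_i^B$ on some node $u'\supseteq u$. Since $i>r$,
\[
\overline{\Lambda_i^A}(u')+\overline{\Lambda_i^B}(u')>\theta_i(a+1)=\theta_i(a)+\phi_i/4^i.
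\]
Each term on the left is at most $\theta_i(a)$, so each exceeds $\lambda_i$. Lemma~\ref{lem:plans}(c) now gives $u'\subseteq X_i$. The nodes lifted by this \textsc{Spread} are disjoint and each has an overfull child, so their total size is at most $2|X_i|$.

Phases 1 and 2 therefore have expected cost $O(\sum_i2^i\phi_i|X_i|)$. By Lemma~\ref{lem:overlap},
\[
2^i\phi_i|X_i|\le2^{3/2}\,16^i\phi_i^{-1/2}\sum_{x\in B}\sqrt{M_A(x)}=2^{3/2}\,2^{-i}\omega^{-1}\sum_{x\in B}\sqrt{M_A(x)}.
\]
Summing over $i$ completes the proof.
\end{proof}

\subsection{Choosing and Scheduling the Merges}

A \defn{window} of level $j$ is a set of marks $W=\{x_{(l-1)2^j+1},\dots,x_{l2^j}\}$, where $1\le2^j\le\phi_0b$. Write $\fin(W)=l2^j$. If $j\ge1$, the \defn{children} of $W$ are its earlier half $W_1$ and its later half $W_2$.

\paragraph{Active marks.}
The \defn{elders} of $W$ are the earlier siblings of $W$ and of its ancestors. There are at most $L$ of them. A mark $x_t$ \defn{trusts} a window $E$ if $t\ge\fin(E)+\omega|E|$. Define the set $A(W)$ of \defn{active} marks of $W$ to consist of those $x\in W$ with
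\begin{equation}\label{eq:active}
\sum_{\substack{E\text{ an elder of }W\\x\text{ trusts }E}}\sqrt{M_{A(E)}(x)}<\omega^{-1}.
\end{equation}
Elders end before $W$ begins, so the definition is not circular. Each child of $W$ has all the elders of $W$, so $A(W_1)\cup A(W_2)\subseteq A(W)$. Let $\New(W)=A(W)\setminus(A(W_1)\cup A(W_2))$, with $\New(W)=A(W)$ at level $0$.

\paragraph{Jobs.}
The \defn{job} of a level-$j$ window $W$ produces a plan of age $2j$ for $A(W)$. At level $0$ it installs a fresh plan. At higher levels it uses Lemma~\ref{lem:merge} to merge the plans of $W_1$ and $W_2$, with $B=A(W_2)$. It then installs a fresh plan for $\New(W)$ and merges again, with $B=\New(W)$.

For $x\in W$, define the \defn{charge}
\[
c(x,W)=2^{r(2j)}+\omega^{-1}\one[x\in\New(W)]+\omega^{-1}\sqrt{M_{A(W_1)}(x)}\;\one[x\in A(W_2),\ x\text{ trusts }W_1].
\]
At level $0$, take the first term to be $1$ and omit the last. The \defn{size} of the job is $c(W)=\sum_{x\in W}c(x,W)$. All active sets, chains, and charges are determined by the marks alone.

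\begin{lemma}\label{lem:charges}
The job of $W$ has expected cost $O(c(W))$. Moreover, $c(x,W)\le2\omega^{-1}$, and $\sum_{W\ni x}c(x,W)\le3\omega^{-2}$ for every mark $x$.
\end{lemma}
\begin{proof}
Apply~\eqref{eq:scale} and Lemma~\ref{lem:merge}, using $r(2j-1)=0$ and the fact that maximal functions are at most $1$. The only terms not explicitly covered by the charges come from marks in $W_2$ that do not trust $W_1$. There are at most $\omega|W_1|$ such marks, and each contributes $O(\omega^{-1})$. Their total is $O(|W|)=O(c(W))$.

The bound on one charge holds because $2^k\le\omega^{-1}$ and the two indicators are never both $1$.

Now sum over the windows containing $x$. The first terms contribute at most $1+\sum_i2^i\cdot2L/4^i\le4L+1\le\omega^{-2}$. If $x$ is never active, there is nothing more. Otherwise let $W^*$ be the smallest window in which $x$ is active. The second term is nonzero only for $W=W^*$. The third is nonzero only when $W_1$ is an elder of $W^*$ that $x$ trusts. By~\eqref{eq:active} for $W^*$, the third terms sum to less than $\omega^{-2}$.
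\end{proof}

\paragraph{The schedule.}
The player simulates a server in continuous time. The job of $W$ is released at time $\fin(W)$ and requires $c(W)$ units of work. The server works at rate $13\omega^{-2}$. It always serves an unfinished released job of the lowest level, breaking ties by release time.

This work is only a timer. For each job, choose an independent uniform point in $(0,c(W))$. When the work done on the job reaches that point, the player \defn{executes} the whole job. Step $t$ of the game consists of the executions during $[t,t+1)$. Children are finished before their parent is served, so the plans that a job needs always exist.

\begin{lemma}\label{lem:deadline}
The server finishes the job of $W$ by time $\fin(W)+\omega|W|$.
\end{lemma}
\begin{proof}
Let $W$ have level $j$ and finish at time $t_1$. Let $[t_0,t_1]$ be the longest interval ending at $t_1$ in which the server is continuously serving jobs of level at most $j$, and put $\tau=t_1-t_0$. Then $t_0\le\fin(W)$, and every job served in this interval was released in it.

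Consider first those jobs whose windows have length at most $\tau$. They exist only if $\tau\ge1$. Their marks arrive in $(t_0-\tau,t_1]$, so there are at most $3\tau$ such marks. By Lemma~\ref{lem:charges}, these jobs have total size at most $9\tau\omega^{-2}$.

Among the longer windows, at most one per level is released in the interval. Their jobs have total size at most $2\omega^{-1}\cdot2^{j+1}$. Hence $13\tau\omega^{-2}\le9\tau\omega^{-2}+4\omega^{-1}2^j$, which gives $\tau\le\omega2^j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:game}(a)]
The server's schedule is determined by the marks. If it does $y_W$ units of work on $W$ during step $t$, then that job is executed in step $t$ with probability $y_W/c(W)$. The cost of the job depends only on the marks and the coins, so it is independent of this event. The expected cost of the step is therefore $O(\sum_Wy_W)=O(\omega^{-2})=O(L)$.
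\end{proof}

\subsection{Showing That Marked Leaves Are Supplied}

Fix a step $t$ and a marked leaf $z$, and condition on the execution times. Call a window \defn{live} if, after step $t$, its job has been executed but its parent's job (if any) has not. The current transfers are exactly those of the live windows' plans. The coins of all regions of these plans are independent, by Lemma~\ref{lem:merge}.

For a live window $W$ and a node $v\ni z$, use the chains of $W$'s plan to define
\[
\Lambda_i^W[v]=\sum_{x\in A(W)}\frac{\one[v_i(x)\supseteq v]}{|v_i(x)|},\qquad
G[v]=\sum_{W\text{ live}}\Big(\Lambda_k^W[v]+\sum_{i<k}2^{-i}\Lambda_i^W[v]\Big).
\]
Both quantities are nondecreasing as $v$ descends from the root to $z$. Also $\Lambda_i^W[z]=\Lambda_i^W(z)\le2\phi_i$.

\begin{lemma}\label{lem:live}
We have $\sum_{W\text{ live}}\Lambda_0^W(z)\le1/(12\alpha)$ and $G[z]\ge1/200$.
\end{lemma}
\begin{proof}
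Let $W$ be a live window of level $j$ below the top level. Its parent either ends after time $t$ or is still unfinished. In both cases, using Lemma~\ref{lem:deadline} in the second, we get $t-2^{j+1}<\fin(W)\le t$. So each such level has at most two live windows. The top level has at most $\delta/\phi_0$ windows in all. Every plan with an age has $\Lambda_0\le\phi_0$, so the first sum is at most $2L\phi_0+\delta\le1/(12\alpha)$.

By Lemma~\ref{lem:deadline}, the job of the window $\{z\}$ has been executed, so $z$ belongs to a live window $W$. If $z\in A(W)$, then $G[z]\ge\Lambda_k^W(z)=1$.

Suppose instead that~\eqref{eq:active} fails for $z$ and $W$. Every elder $E$ of $W$ that $z$ trusts was finished by the time $z$ was marked. The parent of $E$ is a proper ancestor of $W$, so its job has not been executed. Thus $E$ is live. Summing Lemma~\ref{lem:plans}(d) over these elders gives $1\le2L\phi_0+100\,G[z]$, and $2L\phi_0\le1/2$.
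\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:game}(b)]
For a live window $W$ and $i<k$, let $\xi_{W,i}$ be the coin of the $i$-region containing $z$, or an independent dummy coin if there is no such region. Only the $i$-transfers of that region affect the balances of nodes containing $z$. So for $v\ni z$,
\[
\bal(v)=1+\sum_{W\text{ live}}\sum_{i<k}\frac{w_i\xi_{W,i}}{p_i}\big(\Lambda_{i+1}^W[v]-\Lambda_i^W[v]\big).
\]
We have $w_0=2\alpha$, $w_{i-1}-w_i=\alpha2^{-i}$, and $w_{k-1}\ge\alpha$. Summation by parts and Lemma~\ref{lem:live} give
\begin{equation}\label{eq:mean}
\E\bal(v)\ge1+\alpha G[v]-3\alpha\sum_{W\text{ live}}\Lambda_0^W[v]\ge\frac34+\alpha G[v].
\end{equation}

Put $\zeta_{W,i}=w_i(\xi_{W,i}/p_i-1)$. Then $\bal(v)-\E\bal(v)=Z^+[v]-Z^-[v]$, where
\[
Z^+[v]=\sum_{W,i}\zeta_{W,i}\Lambda_{i+1}^W[v],\qquad Z^-[v]=\sum_{W,i}\zeta_{W,i}\Lambda_i^W[v].
\]
The $\zeta_{W,i}$ are independent, have mean zero, and have variance at most $4\alpha^2/(K2^i\phi_i)$. (The variance is zero if $p_i=1$.) For $h\in\{i,i+1\}$, the bound $\Lambda_h^W[v]\le2048\phi_i$ and the choice of $K$ give
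\[
\Var(\zeta_{W,i})\,\Lambda_h^W[v]^2\le10^{-6}\,2^{-h}\Lambda_h^W[v].
\]
Hence $\Var Z^\pm[v]\le10^{-6}G[v]$.

For each integer $l\ge0$, the nodes $v\ni z$ with $G[v]\le2^l$ form an initial segment of the path from the root. By Lemma~\ref{lem:doob} and Markov's inequality, $|Z^+|$ exceeds $2^l/8$ somewhere on this segment with probability at most $256\cdot10^{-6}\cdot2^{-l}$. The same holds for $|Z^-|$. With probability at least $0.99$, none of these events occurs for any $l$. In that case $|Z^+[v]-Z^-[v]|\le\max\{1/4,G[v]/2\}$ for all $v\ni z$, and~\eqref{eq:mean} yields
\[
\bal(v)\ge\tfrac12+(\alpha-\tfrac12)G[v]\qquad\text{for all }v\ni z.
\]
Then $z$ is solvent. Lemmas~\ref{lem:transfers} and~\ref{lem:live} give $S(z)\ge\frac12+(\alpha-\frac12)/200\ge100$.
\end{proof}

\section{An Optimal Data Structure for $m\ge(1+\epsilon)n$}\label{sec:upper}

We first handle a bounded number of insertions, and then extend the solution to arbitrary operation sequences.

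Let $\kappa=\delta/64$, and let $N,F\ge1$ be powers of two. An \defn{$(N,F)$-subproblem} starts with at most $N$ elements and at least $F$ free slots, and receives at most $\kappa\min\{N,F\}$ insertions. The algorithm chooses the initial layout; whoever creates the subproblem pays for it. Write
\[
T=\min\{N,F\},\qquad D=\log T,\qquad\rho=N/F,\qquad V(N,F)=(D+1)(9+\rho).
\]

\begin{proposition}\label{prop:sub}
There is a constant $C$ such that every $(N,F)$-subproblem can be solved with expected cost at most $C\cdot V(N,F)$ for each insertion.
\end{proposition}

\subsection{The Recursive Construction}

If $D\le600$, use any valid layout. An insertion then costs at most $2N\le2^{601}\max\{1,\rho\}$. From now on assume $D>600$, and set
\[
L=\min\{D-28,\ \lceil\rho D\rceil+64\},\qquad b=2^L,\qquad s=\frac{T}{64b},\qquad q=\frac{\delta s}{4}.
\]
Then $L\ge64$, and $s$ and $q$ are positive integers. There are at most $\kappa T=\delta sb$ insertions.

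Divide the initial elements, in order, among the $b$ leaves of a supply game, with at most $N/b$ per leaf. Assign each inserted element to the leaf of its predecessor, or to the first leaf if it has no predecessor. The \defn{load} of a node is the number of insertions assigned to its leaves. Choose one uniformly random $\psi\in(0,1]$.

\paragraph{Marks.}
A leaf \defn{emits a mark} whenever its load reaches $ls+\lceil\psi s\rceil$ for an integer $l\ge1$. We then find the smallest node that contains it and has an unmarked leaf. We mark the leftmost unmarked leaf of that node and play one step of the supply game.

A leaf of load $y$ has emitted between $y/s-2$ and $y/s$ marks. In particular, the game has at most $\delta b$ steps. For fixed $\psi$, the sequence of marks is fixed.

\paragraph{Cells.}
A node $v$ is \defn{heavy} if its load is at least $(3+\psi)s|v|$. The \defn{cells} are the maximal heavy nodes, together with the leaves that lie in no heavy node. They partition the leaves.

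The allocation $S$ determines which slots belong to which cell. The first $y$ leaves together own a prefix of the array, whose length is their number of initial elements plus $\lfloor(F/b)\sum_{z\le y}S(z)\rfloor$. Call a cell $v$ \defn{rich} if $S(v)\ge17|v|$, and define
\[
N_v=\frac{2N|v|}{b},\qquad F_v=\begin{cases}16F|v|/b&\text{if $v$ is rich,}\\F|v|/(4b)&\text{otherwise,}\end{cases}\qquad T_v=\min\{N_v,F_v\}.
\]
These are powers of two.

\begin{lemma}\label{lem:cells}
Every leaf of a heavy node is marked. Every cell $v$ has at most $N_v$ elements and at least $F_v$ free slots, and satisfies
\[
q|v|\le\kappa T_v\qquad\text{and}\qquad T_v\le16T|v|/b\le T/2.
\]
\end{lemma}
\begin{proof}
The leaves of a heavy node $v$ have emitted at least $|v|$ marks. Each such mark lands in $v$ unless $v$ is already fully marked. This proves the first claim.

A heavy node has $3s|v|\le\delta sb$. So the root is not heavy, and every cell has $|v|\le\delta b$. The parent of a cell $v$ is not heavy, so the load of $v$ is less than $8s|v|=T|v|/(8b)$. Thus $v$ has at most $N_v$ elements. Its number of free slots is at least
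\[
\frac{F\,S(v)}{b}-1-\frac{F|v|}{8b}\ge\frac Fb\Big(S(v)-\frac{|v|}4\Big)\ge F_v,
\]
where we used $F/b\ge8$ and $S\ge1/2$. The remaining claims follow from $T|v|/(4b)\le T_v\le16T|v|/b$.
\end{proof}

\paragraph{Implementing an insertion.}
To \defn{rebuild} a cell $v$, we start a new $(N_v,F_v)$-subproblem on its elements and slots, with new random bits. The initial layout is obtained by doing this for every leaf.

On an insertion, we first update the loads, the supply game, and the cells. We then rebuild each cell $v$ that
\begin{enumerate}[noitemsep,label=(\roman*)]
\item has just become heavy, or
\item lies inside a node in which a redistribution was just made, or
\item received the insertion and now has load congruent to $\lceil\psi q|v|\rceil$ modulo $q|v|$.
\end{enumerate}
If the new element's cell is rebuilt, the element becomes part of that cell's initial layout. Otherwise we pass the insertion to the cell's subproblem.

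A cell $v$ that is not rebuilt was already a cell. Each redistribution was in a node disjoint from $v$ or strictly inside it, so $v$ keeps its slots and its value $S(v)$. By (iii), a subproblem receives fewer than $q|v|\le\kappa T_v$ insertions before it is replaced. The construction is therefore valid.

\subsection{Analyzing an Insertion}

\begin{lemma}\label{lem:rebuild}
For any fixed insertion, the expected cost of the rebuilds is at most $C_1(1+\rho D)$, where $C_1$ is an absolute constant.
\end{lemma}
\begin{proof}
Rebuilding $v$ costs at most $2N|v|/b$. The insertion changes the loads of $L+1$ nodes, and these loads are determined by the input. Each such node $v$ satisfies (i) with probability at most $1/(s|v|)$, and (iii) with probability at most $1/(q|v|)$.

A mark is emitted with probability at most $1/s$. For every $\psi$ that causes this, Proposition~\ref{prop:game}(a) bounds the expected total size of the cells in (ii) by $O(L)$.

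The expected cost is thus $O(LN/(bs))=O(L\max\{1,\rho\})$. Use $L\le D$ when $\rho\ge1$, and $L\le\rho D+65$ when $\rho<1$.
\end{proof}

\begin{lemma}\label{lem:drop}
Fix an insertion and a value of $\psi$. Let $v$ be the cell containing the insertion's leaf just before the insertion. Then, at that moment,
\[
\E\,V(N_v,F_v)\le V(N,F)-\tfrac12(1+\rho D).
\]
\end{lemma}
\begin{proof}
The cell $v$ is determined by the input and $\psi$. The ratio $N_v/F_v$ is $\rho/8$ if $v$ is rich, and $8\rho$ otherwise.

Suppose that $v$ is heavy, so all its leaves are marked. By Proposition~\ref{prop:game}(b) and Markov's inequality, with probability at least $49/50$ at least half of them have $S\ge100$. In that case $v$ is rich. So $\E[N_v/F_v]\le\rho/8+8\rho/50\le\rho/2$. Since $\log T_v\le D-1$,
\[
\E\,V(N_v,F_v)\le D(9+\rho/2)\le V(N,F)-9-\rho D/2.
\]

Otherwise $v$ is a leaf, so $\log T_v\le D-L+4$ and $V(N_v,F_v)\le(D-L+5)(9+8\rho)$. If $L=\lceil\rho D\rceil+64$, then
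\[
V(N,F)-V(N_v,F_v)\ge9(L-4)-8\rho D\ge1+\rho D.
\]
If $L=D-28$, then $V(N_v,F_v)\le264(9+\rho)\le V(N,F)/2$. This suffices because $V(N,F)\ge1+\rho D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sub}]
Take $C=\max\{2^{601},2C_1\}$ and use induction on $T$. The case $D\le600$ was handled above. Otherwise, condition on $\psi$ and on the randomness of the supply game. This fixes the input of every recursive subproblem, and each subproblem has its own independent random bits. Since $T_v\le T/2$, an insertion passed to $v$ has conditional expected cost at most $C\cdot V(N_v,F_v)$. By Lemmas~\ref{lem:rebuild} and~\ref{lem:drop}, the total expected cost is at most
\[
C_1(1+\rho D)+C\cdot V(N,F)-\tfrac C2(1+\rho D)\le C\cdot V(N,F).\qedhere
\]
\end{proof}

\subsection{Handling Arbitrary Insertions and Deletions}

\begin{theorem}\label{thm:upper}
For every $m$, there is a randomized list-labeling algorithm on $m$ slots with the following guarantee. Consider any operation of any fixed sequence. If the array holds $n$ elements before the operation and $f=\min\{n,m-n\}$, then the operation has expected cost
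\[
O\left(1+\frac{n\log(f+2)}{f+1}\right).
\]
\end{theorem}
\begin{proof}
Let $n_t$ and $f_t$ be the values of $n$ and $f$ before operation $t$. We divide time into epochs. If an epoch starts at operation $t'$ and $f_{t'}<4/\kappa$, it consists of that one operation, performed arbitrarily.

Otherwise, take powers of two $N\in[n_{t'},2n_{t'})$ and $F\in(f_{t'}/2,f_{t'}]$. Choose the length of the epoch uniformly from $\{\kappa F/2+1,\dots,\kappa F\}$, and treat the epoch as an $(N,F)$-subproblem. Deleted elements remain as placeholders until the epoch ends. Each new element goes immediately after its undeleted predecessor, or first if it has none. The last operation of every epoch discards the placeholders and creates the next epoch's initial layout.

Fix an operation $t$. No operation costs more than $n_t+1$, so we may assume $f_t\ge8/\kappa$. Both $n$ and $f$ change by at most one per operation. Hence the epoch containing $t$ is of the second kind, starts in $I=[t-2\kappa f_t,t]$, and has $N=\Theta(n_t)$ and $F=\Theta(f_t)$. Conditioned on the epoch boundaries, Proposition~\ref{prop:sub} bounds the expected cost within the subproblem by $O((n_t/f_t)\log f_t)$.

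It remains to bound the probability that $t$ ends an epoch. An epoch starting at $t'\in I$ has $f_{t'}\ge f_t/2$. Its length is therefore uniform over more than $\kappa f_t/8$ values, all larger than $\kappa f_t/8$. So at most $17$ epochs start in $I$, and each ends at $t$ with conditional probability at most $8/(\kappa f_t)$. Creating the next layout adds $O(n_t/f_t)$ to the expected cost.
\end{proof}

If $m\ge(1+\epsilon)n$ and $\epsilon\le1$, then $f\ge\epsilon n$. Since $\log(f+2)/(f+1)$ is decreasing, we obtain the following.

\begin{corollary}\label{cor:eps}
If $m\ge(1+\epsilon)n$ with $0<\epsilon\le1$, then each operation has expected cost $O(\epsilon^{-1}\log(\epsilon n+2))$. In particular, the expected cost is $O(\log n)$ whenever $m\ge(1+\Omega(1))n$.
\end{corollary}

\begin{remark}
The algorithm of~\cite{Zeno} has two further properties that ours lacks. It is history independent, and in the linear regime it leaves only $O(1)$ empty slots between consecutive elements. For small constant $\epsilon$, the first property is incompatible with cost $o(\log^{3/2}n)$, by the lower bound in~\cite{Zeno}. We do not know whether the second is compatible with cost $O(\log n)$. Our bounds count element moves, and we have not tried to optimize computation time or constants.
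\end{remark}

\section{A Lower Bound for All Solutions}\label{sec:lower}

We now show that Corollary~\ref{cor:eps} is tight, even if amortization is allowed.

\begin{theorem}\label{thm:lower}
Let $1/n\le\epsilon\le1$ and $m=\lceil(1+\epsilon)n\rceil$. For every randomized list-labeling algorithm on $m$ slots, there are arbitrarily long operation sequences, with at most $n$ elements present at any time, whose expected amortized cost is $\Omega(\epsilon^{-1}\log(\epsilon n+2))$.
\end{theorem}

The main step is to show that using only a $\Theta(1/\log F)$ fraction of the $F$ free slots can force $\Omega(n)$ moves.

\begin{proposition}\label{prop:batch}
There is a constant $F_0$ such that the following holds whenever $F_0\le F\le4n$. There is a random batch of insertions, of fixed length $\Theta(F/\log F)$ and at most $F/400$, on which every algorithm has expected cost at least $n/11000$ from every starting layout with $n$ elements and $F$ free slots.
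\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that $\epsilon n\ge F_0$. Insert $n'=n-\lfloor\epsilon n/2\rfloor$ elements. The number $F$ of free slots then satisfies $\epsilon n\le F\le2\epsilon n\le4n'$. Repeatedly insert an independent batch from Proposition~\ref{prop:batch} and delete it again. At most $n$ elements are ever present. Each round has $O(F/\log F)$ operations and expected cost $\Omega(n)$.

If $\epsilon n<F_0$, insert $n-1$ elements, leaving $O(1)$ free slots. Repeatedly insert an element at a uniformly random rank and delete it. Each insertion must move all the elements between its rank and some free slot, which costs $\Omega(n)=\Omega(\epsilon^{-1})$ in expectation.

In both cases, averaging over the random input gives a fixed sequence with the claimed cost.
\end{proof}

\begin{corollary}\label{cor:fill}
The optimal expected total cost of filling an empty array of $m$ slots by $m$ insertions is $\Theta(m\log^2m)$.
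\end{corollary}
\begin{proof}
For the upper bound, sum Theorem~\ref{thm:upper} over $n=0,\dots,m-1$. For the lower bound, insert $\lceil m/2\rceil$ elements, and then apply independent batches while $F\ge\sqrt m$. Each batch uses an $O(1/\log m)$ fraction of the free slots. So there are $\Omega(\log^2m)$ batches, each of expected cost $\Omega(m)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:batch}}

By fixing its random bits, we may assume that the algorithm is deterministic. Call the $n$ starting elements \defn{old}. They divide the array into \defn{gaps} $0,\dots,n$. For a free slot $e$, let $y(e)$ be the index of its current gap.

We split each insertion into \defn{moves}, in which one element slides across free slots only, followed by the \defn{placement} of the new element in a free slot. One move per displaced element suffices: first move the elements that go left, in increasing order, and then those that go right, in decreasing order.

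We use the kernel $P_\sigma(y)=\sigma/(\sigma^2+y^2)$. The Cauchy distribution of scale $\sigma$ has density $P_\sigma/\pi$. Such a variable exceeds $t\sigma$ in absolute value with probability at most $2/(\pi t)$. A sum of independent Cauchy variables is Cauchy, and their scales add.

\paragraph{The batch.}
Let $h$ be the least integer with $h2^h\ge40000F$. The batch has $2^h=\Theta(F/\log F)$ insertions. If $F_0$ is large enough, then $2^h\le F/400\le n/100$. For $0\le j\le h$, put
\[
\sigma_j=2^{j-h}\cdot\frac n{100}\ge1.
\]
Split the batch into dyadic windows, where a level-$j$ window has $2^j$ insertions. Each window $W$ gets a real \defn{center} $c_W$. The top window has center $n/2$. Every other window, of level $j$, adds an independent Cauchy variable of scale $\sigma_j$ to its parent's center. The insertion of a level-$0$ window goes at the front of the gap whose index is nearest to that window's center.

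\paragraph{The potential.}
Let $\mu=\sigma_h/(100F)$. For a level-$j$ window $W$, define at each moment
\[
u_W=\mu\sum_{\text{free slots }e}P_{\sigma_j}(y(e)-c_W),\qquad\Phi_W=\frac{u_W}{1+u_W}.
\]
Thus $\Phi_W$ measures the free space near $c_W$, with diminishing returns. Placements only decrease it. We use three quantities, each an expectation averaged over the level-$j$ windows $W$:
\begin{itemize}[noitemsep]
\item $\beta_j$, for the value of $\Phi_W$ at the start of $W$;
\item $\gamma_j$, for the sum of all increases of $\Phi_W$ caused by moves during $W$;
\item $\ell_j$, for the total decrease of $\Phi_W$ caused by placements during the first half of $W$.
\end{itemize}
Since $P_\sigma\le1/\sigma$, we have $\beta_h\le1/100$. Put $\gamma=\sum_{j=1}^h\gamma_j$.

We first show that a single move cannot help at many levels at once.

\begin{lemma}\label{lem:move}
The expected number of moves is at least $\sigma_h\gamma/11$.
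\end{lemma}
\begin{proof}
Moving an element that is not old changes no $u_W$. Moving an old element by $d$ slots shifts $d$ free slots from one gap to an adjacent gap. Put $a=\mu d$, and view this as sliding a mass $a$ continuously through unit distance.

Consider a window $W$ of scale $\sigma$. When the mass is at $y$, write $P=P_\sigma(y-c_W)$. Then $u_W\ge aP$. Also $|P_\sigma'|\le2\sigma^{-1/2}P_\sigma^{3/2}$ everywhere. Therefore
\[
\sigma\left|\frac{d\Phi_W}{dy}\right|\le\frac{2\sqrt\sigma\,aP^{3/2}}{(1+aP)^2}\le2\min\left\{\frac a\sigma,\sqrt{\frac\sigma a}\right\}.
\]
The first bound in the minimum uses $P\le1/\sigma$, and the second uses $(aP)^{3/2}\le(1+aP)^2$.

The move belongs to one window at each level. Summing the two geometric series, the changes to these windows' potentials, weighted by their scales, total at most $4+2/(1-2^{-1/2})<11$. Now sum over all moves and take expectations. Level $j$ has $2^{h-j}$ windows, so the weighted increases have expected total $\sum_j2^{h-j}\sigma_j\gamma_j=\sigma_h\gamma$.
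\end{proof}

Next, the random centers prevent the algorithm from gaining potential when the scale shrinks.

\begin{lemma}\label{lem:descend}
For $1\le j\le h$, we have $\beta_{j-1}\le\beta_j+(\gamma_j-\ell_j)/2$.
\end{lemma}
\begin{proof}
Let $W'$ be a child of a level-$j$ window $W$. The offset $c_{W'}-c_W$ is independent of $c_W$ and of the layout at the start of $W'$. Condition on these two. Since $\sigma_{j-1}+\sigma_{j-1}=\sigma_j$, we have
\[
\E\,P_{\sigma_{j-1}}(y-c_{W'})=P_{\sigma_j}(y-c_W)\qquad\text{for every }y.
\]
So $\E u_{W'}=u_W$ at the start of $W'$, and concavity gives $\E\Phi_{W'}\le\Phi_W$ at that moment. The average expected value of $\Phi_W$ is $\beta_j$ at the start of the first child, and at most $\beta_j+\gamma_j-\ell_j$ at the start of the second. Average over the two children.
\end{proof}

Finally, the insertions drain potential at every level.

\begin{lemma}\label{lem:loss}
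If $\gamma\le1/10$, then $\ell_j\ge1/(5h)$ for $1\le j\le h$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:descend} gives $\beta_j+\gamma_j\le\beta_h+\gamma\le0.11$. Choose a uniformly random level-$j$ window $W$ and a uniformly random insertion in its first half. Let $c$ be the center of that insertion's level-$0$ window.

Just before the placement, $\Phi_W$ is at most its starting value plus its increases during $W$. By Markov's inequality, it exceeds $1/2$ with probability at most $0.22$. The variable $c-c_W$ is Cauchy of scale less than $\sigma_j$, so $\Pr[|c-c_W|>10\sigma_j]\le0.07$. Likewise $c-n/2$ is Cauchy of scale less than $n/100$, so $\Pr[c\notin[0,n]]\le0.02$.

Thus, with probability at least $1/2$, we have $u_W\le1$ and the placement uses a free slot in a gap within $11\sigma_j$ of $c_W$. Such a placement lowers $u_W$ by at least $\mu/(122\sigma_j)$, and lowers $\Phi_W$ by at least a quarter of that. Hence
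\[
\ell_j\ge2^{j-1}\cdot\frac12\cdot\frac{\mu}{488\,\sigma_j}=\frac1{1952}\cdot\frac{2^h}{100F}\ge\frac1{5h}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:batch}]
If $\gamma\le1/10$, then Lemmas~\ref{lem:descend} and~\ref{lem:loss} give $\beta_0\le\frac1{100}+\frac1{20}-\frac1{10}<0$. This is impossible, since potentials are nonnegative. So $\gamma>1/10$, and by Lemma~\ref{lem:move} the expected cost is at least $\sigma_h/110=n/11000$.
\end{proof}

\section{Related work}\label{sec:related}

\paragraph{Upper bounds.}
Willard~\cite{Willard} made the $O(\log^2n)$ bound of~\cite{IKR} hold in the worst case. Bender and Hu~\cite{BenderHu} gave extra space to the locations of recent insertions, and obtained cost $O(\log n)$ on several natural input patterns. Layered list labeling~\cite{Layered} combines the guarantees of different list-labeling algorithms. Saks~\cite{Saks} surveys the earlier literature.

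The closest predecessors of our algorithm are~\cite{Zeno} and~\cite{SeeSaw}. The idea of letting a subproblem's density control how it is maintained comes from the Zeno embedding of~\cite{Zeno}. The See-Saw algorithm~\cite{SeeSaw} showed that skewing free space toward past insertions, at randomly chosen time scales, can offset the loss of density on every input. The supply game builds on that insight. It treats many levels of the tree together, and it reuses earlier random choices when batches merge. Handling deletions by placeholders and periodic rebuilding is standard, and is also done in~\cite{SeeSaw}.

\paragraph{Lower bounds.}
In the linear regime, $\Omega(\log^2n)$ is necessary for smooth algorithms~\cite{DietzZhang} and for deterministic ones~\cite{BKS12}. History-independent algorithms require $\Omega(\epsilon^{-1}\log^{3/2}n)$ for $\epsilon$ between $n^{-1/3}$ and a small constant~\cite{Zeno}. For arbitrary randomized algorithms, Bul\'anek, Kouck\'y, and Saks~\cite{BKS13} proved that $n$ insertions can require expected total cost $\Omega(n\log n)$ whenever $m=n^{O(1)}$. Seybold~\cite{Seybold} asked whether a cost close to $\epsilon^{-1}+\log n$ is possible. Theorem~\ref{thm:lower} rules this out: at $\epsilon=1/\log n$ it gives $\Omega(\log^2n)$.

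\paragraph{Techniques from other areas.}
Merging dyadic windows is the logarithmic method of Bentley and Saxe~\cite{BentleySaxe}, and running such merges in the background goes back to Overmars and van Leeuwen~\cite{Overmars}. The \textsc{Spread} operation is a form of the Calder\'on--Zygmund decomposition~\cite{CZ}, and Lemma~\ref{lem:overlap} is a local use of the weak-type inequality for the dyadic maximal function. Sampling the terms of a telescoping sum and reweighting them by inverse probabilities is the debiasing technique of McLeish~\cite{McLeish} and of Rhee and Glynn~\cite{RheeGlynn}. The quantity $u_W$ in Section~\ref{sec:lower} is, up to scaling, the Poisson integral of the free space.

\end{document}
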